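\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

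\begin{document}
\title[Teichm\"uller Disks That Are Holomorphic Retracts]
{Teichm\"uller Disks That Are Holomorphic Retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman and Markovic conjectured that a Teichm\"uller disk is a holomorphic
retract of Teichm\"uller space exactly when its quadratic differential has no
unmarked zero of odd order. We prove this in genus zero and in every genus at
least five, with any number of marked points, by renormalizing a retraction
near the boundary of the disk. We also show that the conjecture is false for
tori with at least three marked points.
\end{abstract}

\maketitle
\tableofcontents

% ================================================================
\section{Introduction}
% ================================================================

Throughout, $\T=\T_{g,n}$ is the Teichm\"uller space of surfaces of genus $g$
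with $n$ marked points, where $3g-3+n\geq1$. A quadratic differential $q$ on
$X\in\T$ is nonzero, and is holomorphic except for at most simple poles at the
marked points. Replacing its flat coordinates $x+iy$ by $x+ty$, with $t$ in the
upper half-plane $\HH$, defines the Teichm\"uller disk
\[
\tau_q:\HH\longrightarrow\T .
\]
This disk is a \emph{holomorphic retract} if $\Phi\circ\tau_q=\mathrm{id}$ for
some holomorphic map $\Phi:\T\to\HH$.

Royden proved that the Teichm\"uller metric is the Kobayashi metric of $\T$
\cite{Royden}. The retracts are the disks on which it also equals the
Carath\'eodory metric. Kra showed, using period matrices, that $\tau_q$ is a
retract if all zeros of $q$ at unmarked points have even order \cite{Kra}; see
also \cite{McMullen,GM}. Markovic found the first disks that are not retracts
\cite{Markovic}. Gekhtman--Markovic then conjectured that Kra's condition is
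necessary in every $\T_{g,n}$, and proved this for $\T_{0,5}$ and $\T_{1,2}$
\cite{GM}. Recently, Lin--Su treated the closed surface of genus two
\cite{LinSu}, and Lin--Markovic compared the two metrics for surfaces of
arbitrary type \cite{LinMarkovic}. As far as we know, the conjecture had not
been decided for any Teichm\"uller space of dimension greater than three.

Our main theorem proves it outside four genera.

\begin{theorem}\label{thm:main}
Let $g=0$ or $g\geq5$, and let $n$ be arbitrary. A Teichm\"uller disk $\tau_q$
is a holomorphic retract of $\T_{g,n}$ if and only if every zero of $q$ at an
unmarked point has even order.
\end{theorem}

\begin{corollary}\label{cor:distance}
Let $g=0$ or $g\geq5$. The Carath\'eodory and Teichm\"uller distances between
two distinct points of $\T_{g,n}$ agree if and only if the quadratic
differential of the Teichm\"uller map between them has no unmarked zero of odd
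order.
\end{corollary}

Some restriction on the genus is needed, because the conjecture is false in
general.

\begin{theorem}\label{thm:example}
For every $n\geq3$, the space $\T_{1,n}$ retracts holomorphically onto a
Teichm\"uller disk whose quadratic differential has three simple zeros at
unmarked points.
\end{theorem}

We do not determine all retracts in the genera $1\leq g\leq4$; see
Remark~\ref{rem:low}.

The main difficulty in Theorem~\ref{thm:main} is that the known obstruction
comes from deforming the horizontal cylinders of a differential independently
of one another. It gives nothing for a differential with a single cylinder in
every periodic direction. Such differentials, with odd zeros, occur among the
cyclic covers of the pillowcase in arbitrarily large genus.

We obtain a new obstruction by adapting the scheme of Xu's harmonic-map proof
of Mostow rigidity \cite{Xu}. Xu recenters a map by isometries along a ray to
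the boundary, shows that an invariant norm of its differential tends to the
sharp value there, and uses cocompactness to carry this value back to the
interior. Our invariant is
\begin{equation}\label{eq:kappa}
\kappa(q):=\max_{\Phi:\T\to\HH}
\frac{|(\Phi\circ\tau_q)'(i)|}{\Im\Phi(\tau_q(i))}\leq1,
\end{equation}
and its sharp value $\kappa(q)=1$ characterizes retracts.

Let $\kappa(q)=1$, and move $q$ a distance $s$ in period coordinates. On the
new disk, the retraction restricts to a self-map of $\HH$ whose hyperbolic
derivative at $i$ is $1-O(s^2)$. We recenter at distance $T$ along a ray. For
most rays the recentered map is still nearly an isometry, provided $se^T$ is
small. On the other hand, a perturbation with Lyapunov exponent $\lambda>0$ has
grown to size about $se^{(1+\lambda)T}$. Recurrence to a compact part of moduli
space takes the place of cocompactness, and produces new differentials with
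$\kappa=1$. The result is Theorem~\ref{thm:tangent}: every Lyapunov exponent
transverse to the locus $\{\kappa=1\}$ vanishes.

Two cases remain. If the locus is a proper part of a stratum, we use the
Apisa--Wright classification of geminal varieties \cite{AW} and the formula of
Eskin--Kontsevich--Zorich \cite{EKZ} to show that $1\leq g\leq4$. If it contains
a component of a stratum, we let two odd singularities collide and get a
contradiction from the Picard--Lefschetz formula. Theorem~\ref{thm:example}
comes from one of the surfaces left over in the first case. Its retraction is
built from the period map of cubic surfaces \cite{ACT}.

The closest predecessors are \cite{Markovic,GM}. The averaging step in
Proposition~\ref{prop:collision} is their criterion, and the collision extends
Markovic's degeneration of an $L$-shaped pillowcase. The relevance of geminal
varieties to this problem is pointed out in \cite{AW}. Lemma~\ref{lem:contact}
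uses the failure of smoothness of the $L^1$ norm that was exploited by Royden.
Vanishing exponents were used to bound the genus in \cite{EKZ}, and Apisa
studied the corresponding transverse question for Abelian differentials
\cite{Apisa}.

% ================================================================
\section{The retract locus is linear}\label{sec:linear}
% ================================================================

By Montel's theorem, the maximum in \eqref{eq:kappa} is attained and $\kappa$ is
upper semicontinuous. It is invariant under the mapping class group. By the
Schwarz lemma, $\kappa(q)=1$ exactly when $\tau_q$ is a retract. Hence
\[
\RR:=\{q:\kappa(q)=1\}
\]
is a closed $\mathrm{GL}^+(2,\R)$-invariant subset of the moduli space of
quadratic differentials.

Let $\Sigma$ consist of the zeros of $q$ and the marked points. A point of
$\Sigma$ is \emph{odd} or \emph{even} according to the order of $q$ there, so
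poles are odd. A stratum is specified by the orders at the marked points and
the orders of the unmarked zeros. We only consider strata with an unmarked odd
zero.

Let $\wh X\to X$ be the connected double cover on which $q=\omega^2$, and let
$\iota$ be its involution. A subscript $-$ denotes the $(-1)$-eigenspace of
$\iota$. The class
\[
[\omega]=a+ib\in H^1_-(\wh X,\wh\Sigma;\C)
\]
is a holomorphic coordinate on the stratum. We write $q+w$ for the differential
with coordinate $[\omega]+w$. Let
\[
\pr:H^1_-(\wh X,\wh\Sigma;\R)\longrightarrow H^1_-(\wh X;\R)
\]
be the projection. Its kernel has a basis $\{\ell_z\}$ indexed by the even
points $z$. The class $\ell_z$ moves $z$ and fixes all absolute periods.
Monodromy permutes these classes up to sign.

Put $g_T:=\operatorname{diag}(e^T,e^{-T})$, and let $r_\theta$ be the rotation
by $\theta$. Cohomology classes are always carried along orbits by parallel
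transport. We use the continuous norms $\|\cdot\|_q$ of \cite{AGY}, for which
Oseledets' theorem applies to transport along $g_T$.

We apply the following two results to the double covers.

\begin{theorem}[Eskin--Mirzakhani--Mohammadi \cite{EMM}]\label{thm:EMM}
A closed $\mathrm{GL}^+(2,\R)$-invariant subset of a stratum is a finite union
of affine invariant manifolds. Each such manifold $\M$ is connected, closed and
immersed, and its local branches are open pieces of subspaces $V\otimes\C$ with
$V$ real. Its unit-area locus $\M_1$ carries an $\mathrm{SL}(2,\R)$-invariant
probability measure $\mu$ of full support, which is ergodic for $g_T$.
\end{theorem}

\begin{theorem}[Avila--Eskin--M\"oller \cite{AEM}, Filip \cite{Filip1,Filip2}]
\label{thm:Forni}
The subspace $\pr V$ is symplectic. Let $F$ be its symplectic complement in
$H^1_-(\wh X;\R)$. If all Lyapunov exponents of $F$ for $\mu$ vanish, then
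parallel transport in $\M$ preserves the Hodge norm on $F$.
\end{theorem}

For the second assertion, $F$ is a variation of Hodge structure over a
quasi-projective base by \cite{Filip1}, and has relatively compact monodromy by
\cite{Filip2}. Its Hodge decomposition is then flat by the theorem of the fixed
part.

Suppose that $\RR$ meets our stratum. Apply Theorem~\ref{thm:EMM} to the
intersection, and fix one of the resulting manifolds $\M$ that is contained in
no other. Call $x\in\M$ \emph{regular} if it lies on only one local branch of
the union. Regular points form an open set of full measure. At such a point,
for small $w$,
\begin{equation}\label{eq:regular}
x+w\in\RR\quad\Longleftrightarrow\quad w\in V\otimes\C .
\end{equation}

% ================================================================
\section{Boundary renormalization of a retraction}
% ================================================================

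We first estimate $\kappa$ after recentering along a ray. Sets of angles are
measured by normalized Lebesgue measure.

\begin{lemma}\label{lem:recenter}
If $\kappa(q)\geq1/2$, then for $T\geq0$ and $0<c<1$,
\[
\bigl|\{\theta:\kappa(g_Tr_\theta q)\leq1-c\}\bigr|
\leq\frac4c\,\bigl(1-\kappa(q)\bigr)e^{2T}.
\]
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(q)$ and let $\Phi$ be extremal in \eqref{eq:kappa}. In disk
coordinates, $\Phi\circ\tau_q$ becomes a map $\psi:\D\to\D$ with $\psi(0)=0$ and
$|\psi'(0)|=\kappa$. The differential $g_Tr_\theta q$ generates the same
Teichm\"uller disk, recentered at a point $z$ that runs uniformly over the
circle of radius $r=\tanh T$. Hence
\[
\kappa(g_Tr_\theta q)\geq\frac{(1-r^2)|\psi'(z)|}{1-|\psi(z)|^2}.
\]
On this circle the mean of $\log|\psi'|$ is at least $\log\kappa$, and the mean
of $|\psi|^2$ is at least $\kappa^2r^2$. By concavity of the logarithm, the mean
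of $-\log\kappa(g_Tr_\theta q)$ is at most
\[
-\log\kappa+\log\frac{1-\kappa^2r^2}{1-r^2}
=-\log\kappa+\log\bigl(1+(1-\kappa^2)\sinh^2T\bigr)
\leq4(1-\kappa)e^{2T}.
\]
Now apply Chebyshev's inequality.
\end{proof}

The differential of a holomorphic map $\Phi:\T\to\HH$ at $X$ is an integrable
quadratic differential. Write it as $\varphi q$, with $\varphi$ meromorphic. The
Schwarz lemma gives
\begin{equation}\label{eq:L1}
\Bigl|\int_X\varphi\,|q|\Bigr|\leq\int_X|\varphi|\,|q|\leq2\Im\Phi(X).
\end{equation}
The ratio of the outer terms is the quotient in \eqref{eq:kappa}. In particular,
\begin{equation}\label{eq:support}
\Phi\circ\tau_q\in\operatorname{Aut}(\HH)
\quad\Longrightarrow\quad d\Phi_X\in\C^*q .
\end{equation}

\begin{lemma}\label{lem:contact}
Let $q\in\RR$ and let $\ell$ be a real class. As $s\to0$ in $\R$,
\[
1-\kappa(q+s\ell)=O(s^2).
\]
If $\ell=\ell_z$ for an even point $z$, then $1-\kappa(q+s\ell)=O(|s|^3)$.
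\end{lemma}

\begin{proof}
\textbf{Step (1).} Let $\Phi\circ\tau_q=\mathrm{id}$. Put $q_s:=q+s\ell$, with
underlying surface $X_s$, and
\[
G(t,s):=\Phi\bigl(\tau_{q_s}(t)\bigr).
\]
The surface $\tau_{q_s}(t)$ underlies the differential with coordinate
$a+s\ell+tb$. So $G$ extends holomorphically near $(i,0)$, and $G(t,0)=t$. The
function $|\partial_tG(i,s)|/\Im G(i,s)$ is smooth for real $s$, is at most
$\kappa(q_s)\leq1$, and equals $1$ at $s=0$. It is therefore $1-O(s^2)$, which
proves the first assertion.

\textbf{Step (2).} Let $\ell=\ell_z$, where $z$ has order $2m\geq0$. Near $z$ we
have $q=dw^2$ with $w=\zeta^{m+1}$. The deformation replaces $dw$ by
$dw+s\,d\chi$, where $\chi$ is a cutoff function equal to $1$ on a disk $U$
about $z$. Thus all $X_s$ contain the same flat disk $U$.

Write $d\Phi_{X_s}=\varphi_sq_s$. By \eqref{eq:support}, $\varphi_0$ is a nonzero
constant. The tangent vector to $s\mapsto X_s$ is represented by
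$\bar\partial\chi\otimes\partial_w$, where $\chi$ may now be replaced by a
cutoff supported in $U$. Stokes' theorem gives
\begin{equation}\label{eq:residue}
\partial_sG(i,s)=\mathrm{const}\cdot\Res_z(\varphi_s\,dw).
\end{equation}

Let $u_s:=e^{-i\alpha_s}\varphi_s$, with $\alpha_s$ chosen so that
$\int u_s|q_s|>0$. Step (1) and \eqref{eq:L1} give
\[
\int_U\bigl(|u_s|-\Re u_s\bigr)|q|=O(s^2).
\]
Divided by $s^2$, the integrand tends to $(\Im\dot u)^2/(2u_0)$ away from $z$,
where a dot denotes the derivative at $s=0$. By Fatou's lemma,
$\Im\dot u\in L^2(U,|q|)$. The function $\dot u$ is meromorphic, and $|q|$ has
density comparable to $|\zeta|^{2m}$. So $\dot u$, and hence $\dot\varphi$, has
a pole of order at most $m$. Therefore $\dot\varphi\,dw$ is holomorphic.

By \eqref{eq:residue}, the first two $s$-derivatives of $G$ vanish at $(i,0)$.
The same argument, applied to the differential with coordinate $a+tb$, shows
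that they vanish at $(t,0)$. Thus $G(t,s)-t$ is divisible by $s^3$, and the
second assertion follows.
\end{proof}

% ================================================================
\section{Identification of the tangent space}
% ================================================================

The next lemma brings the estimate near the boundary of the disk back to a
compact set.

\begin{lemma}\label{lem:propagation}
Let $K\subset\M_1$ be a compact set of regular points, and let $c>0$. There are
$\rho,C>0$ with the following property. Let $q\in\M_1$, let $\ell$ be a real
class, and let $T,L>0$ be such that $s:=\rho e^{-T}/L$ is small enough in terms
of $q$ and $\ell$. Let $\Theta$ be the set of $\theta$ for which
$x=g_Tr_\theta q$ satisfies
\[
x\in K,\qquad|\cos\theta|\geq c,\qquad L\leq\|\ell\|_x\leq2L,\qquad
\dist_x(\ell,V)\geq c\|\ell\|_x .
\]
Then
\[
|\Theta|\leq C\bigl(1-\kappa(q+s\ell)\bigr)e^{2T}.
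\]
\end{lemma}

\begin{proof}
Choose $\rho$ so that, for $x\in K$ and $\|w\|_x\leq2\rho$, the point $x+w$ is
defined and \eqref{eq:regular} holds. The group action takes straight segments
in period coordinates to straight segments. So for $\theta\in\Theta$,
\[
g_Tr_\theta(q+s\ell)=x+w,\qquad
w=s\,(e^T\cos\theta+ie^{-T}\sin\theta)\,\ell .
\]
Here $c\rho\leq\|w\|_x\leq2\rho$, and the direction of $w$ stays away from
$V\otimes\C$. These points lie in a compact set that depends only on $K,c,\rho$
and is disjoint from $\RR$. By semicontinuity, $\kappa\leq1-c'$ on it for some
$c'>0$. Apply Lemma~\ref{lem:recenter} to $q+s\ell$.
\end{proof}

\begin{theorem}\label{thm:tangent}
We have $\ker\pr\subset V$, and all Lyapunov exponents of $F$ vanish.
\end{theorem}

\begin{proof}
\textbf{Step (1).} Let $d$ be the dimension of the stratum. Choose a compact set
$K$ of regular points with $\mu(\M_1\setminus K)<1/(4d)$. By invariance of $\mu$
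and Fatou's lemma, the points $q$ with
\begin{equation}\label{eq:return}
\liminf_{T\to\infty}\bigl|\{\theta:g_Tr_\theta q\notin K\}\bigr|<\frac1{4d}
\end{equation}
have positive measure. Fix such a $q$ for which $r_\theta q$ is Oseledets
regular for almost every $\theta$. Below, $T\to\infty$ along a sequence
realizing \eqref{eq:return}.

\textbf{Step (2).} Suppose that $\ell=\ell_z\notin V$. This class has finitely
many images under monodromy, and none of them lies in $V$. Over $K$, its norm
and its distance from $V$ are therefore bounded above and away from zero. For a
fixed small $c$ and suitable $L\asymp1$, the measure of $\Theta$ is bounded
below. But Lemmas~\ref{lem:propagation} and \ref{lem:contact} give
$|\Theta|=O(s^3e^{2T})=O(e^{-T})$. Hence $\ker\pr\subset V$.

\textbf{Step (3).} Suppose that $F$ has a nonzero exponent. Its spectrum is
symmetric, so the flat bundle $W:=\pr^{-1}F$ has top exponent $\lambda>0$. Let
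$E\subset W$ be the corresponding Oseledets subbundle. Since $W\cap V=\ker\pr$
has exponent zero, $E\cap V=0$. We may assume that $K$ was chosen so that the
angle between $E$ and $V$ is bounded below on it.

For almost every $\theta$, some vector in a fixed basis of $W_q$ has nonzero
component in $E_{r_\theta q}$. So one basis vector $\ell$ has this property on a
set of angles of measure at least $1/d$. For these angles,
$\|\ell\|_x=e^{\lambda T+o(T)}$ at $x=g_Tr_\theta q$, and the direction of
$\ell$ approaches $E_x$. Hence, for small $c$ and large $T$, there is a set of
angles of measure at least $1/(2d)$ on which
\[
x\in K,\quad|\cos\theta|\geq c,\quad
e^{\lambda T/2}\leq\|\ell\|_x\leq e^{2\lambda T},\quad
\dist_x(\ell,V)\geq c\|\ell\|_x .
\]
Divide the range of the norm into $O(T)$ dyadic intervals. For some
$L\geq e^{\lambda T/2}$ we get $|\Theta|\geq c''/T$. But
Lemmas~\ref{lem:propagation} and \ref{lem:contact} give
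\[
|\Theta|=O(s^2e^{2T})=O(L^{-2})=O(e^{-\lambda T}).
\]
This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:pinch}
Let $\gamma\subset\wh X$ be a closed curve that becomes the core of annuli of
arbitrarily large modulus along a path in $\M$. Then every class in $F$ vanishes
on $\gamma$. If $\wh C$ is a flat cylinder in $\wh X$, then shearing and
stretching $\wh C\cup\iota\wh C$ stays in $\M$.
\end{corollary}

\begin{proof}
The squared Hodge norm of $f\in F$ is at least $f(\gamma)^2$ times the modulus
of such an annulus. It is constant along the path by
Theorems~\ref{thm:tangent} and \ref{thm:Forni}, so $f(\gamma)=0$.

This applies to the core $\gamma$ of $\wh C$, by moving along the
$\mathrm{GL}^+(2,\R)$-orbit. The class of the shear projects to a multiple of
the Poincar\'e dual of $[\gamma]-\iota_*[\gamma]$. That class is orthogonal to
$F$, so it lies in $\pr V$. Since $V=\pr^{-1}(\pr V)$, the deformation is
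tangent to $\M$.
\end{proof}

% ================================================================
\section{Vanishing exponents force small genus}
% ================================================================

The purpose of this section is to prove the following statement.

\begin{proposition}\label{prop:genus}
If $F\neq0$, then $1\leq g\leq4$.
\end{proposition}

Regular marked points move freely in $\M$ by Theorem~\ref{thm:tangent}, so in
this section we forget them. By Corollary~\ref{cor:pinch}, the locus of double
covers $(\wh X,\omega)$ is \emph{geminal}: each cylinder can be deformed inside
the locus, either alone or together with one isometric parallel twin.

\begin{theorem}[Apisa--Wright \cite{AW}]\label{thm:AW}
A geminal affine invariant manifold is a component of a stratum, an Abelian
double, a quadratic double, or a full locus of covers of a quadratic double of a
genus zero stratum.
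\end{theorem}

We need only the following consequence, and only when $\dim\pr V\geq4$. The
space $\pr V$ is either $f^*H^1(\wh Y;\R)$ for a translation covering
$f:\wh X\to\wh Y$, possibly of degree one, or the $(-1)$-eigenspace of a
holomorphic involution of $\wh X$.

Assume from now on that $F\neq0$ and $g\neq1$. Put $2r:=\dim\pr V$. Fix
$q\in\M$ whose periods satisfy no rational linear relations other than those
that hold on $V$.

\begin{lemma}\label{lem:cover}
There is a branched cover $\pi:X\to Y=\mathbb P^1$ with $q=\pi^*q_Y$, where
$q_Y$ has $2r+2$ odd points and at most simple poles, such that:
\begin{enumerate}
\item[(i)] the induced map $\wh\pi:\wh X\to\wh Y$ satisfies
$\pr V=\wh\pi^*H^1(\wh Y;\R)$;
\item[(ii)] if $r=1$, then $\wh\pi$ is surjective on $H_1(\,\cdot\,;\Z)$;
\item[(iii)] no zero of $q$ of even order lies over an odd point of $q_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
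Suppose that $r=1$. The duals of the cores of two nonparallel cylinders give
rational classes spanning $\pr V$, as in Corollary~\ref{cor:pinch}. So the
absolute periods of $\omega$ form a lattice $\Lambda$. Integrating $\omega$ from
a fixed point of $\iota$ gives $\wh\pi:\wh X\to\C/\Lambda$, and we divide by
$\pm1$.

Suppose that $r\geq2$ and that $\pr V$ is the $(-1)$-eigenspace of an involution
$\iota'$. Then $\iota'\neq\iota$, since $F\neq0$. The two involutions act
orthogonally on cohomology with nested $(-1)$-eigenspaces. So they commute on
cohomology, and hence on $\wh X$. No nonzero class is invariant under $\iota$
and anti-invariant under $\iota'$. Thus $X$ and $X/\iota'$ have equal genus, and
Riemann--Hurwitz gives $g\leq1$. So $g=0$, and $\pr V$ is pulled back from all
of $H^1(\wh X/\iota\iota';\R)$.

For $r\geq2$ we may therefore assume that $\pr V=f^*H^1(\wh Y;\R)$. The
composition of $f$ with the canonical map of $\wh Y$ is $\iota$-invariant, and
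$f$ itself is not. Hence $\wh Y$ is hyperelliptic, and $f$ intertwines $\iota$
with the hyperelliptic involution. This defines $\pi$.

Finally, suppose that an even zero $z$ lies over an odd point. A path between
the two lifts of $z$ projects to a closed curve in $\wh Y$. Its period is then a
rational combination of absolute periods. This relation fails on $\ell_z\in V$,
contrary to the choice of $q$.
\end{proof}

Let $N$ be the degree of $\pi$, and let $B\subset Y$ consist of the branch
points and the singularities of $q_Y$. Move the points of $B$ arbitrarily,
keeping the orders of $q_Y$ and the monodromy of $\pi$. The resulting covers
stay in $\M$, by (i) and the equality $V=\pr^{-1}(\pr V)$. Every essential
simple closed curve in $Y\setminus B$ can be pinched in this way. So by
Corollary~\ref{cor:pinch}, $F$ vanishes on every component of the preimage in
$\wh X$ of a simple closed curve in $Y\setminus B$.

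Let $\wh\pi^!$ be the transfer on homology. By (i), an anti-invariant class $c$
on which $F$ vanishes is a transfer, and so
\begin{equation}\label{eq:transfer}
c=\frac1N\,\wh\pi^!\wh\pi_*c .
\end{equation}

\begin{lemma}\label{lem:lifts}
Let $\gamma\subset Y\setminus B$ be a simple closed curve with a positive even
number of odd points on each side. Let $k$ be the number of components of
$\pi^{-1}(\gamma)$.
\begin{enumerate}
\item[(a)] If $r=1$, each component has degree at least $N/2$. In particular,
$k\leq2$.
\item[(b)] If $q$ has an odd point over a side containing at least four odd
points, then $k\leq2$.
\item[(c)] If $q$ has odd points over both sides, then $k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step (1).} Fix a lift $\wh\gamma\subset\wh Y$. It is nonseparating. Let
$\gamma_i\subset X$ be the components, of degrees $n_i$, and let
$\wh\gamma_i$ be their lifts over $\wh\gamma$. By \eqref{eq:transfer},
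\[
c_i:=[\wh\gamma_i]-\iota_*[\wh\gamma_i]=\frac{2n_i}N\,\wh\pi^![\wh\gamma]\neq0 .
\]
If $r=1$, then by (ii) some integral class has intersection number one with
$\wh\pi^![\wh\gamma]$. Thus $2n_i/N\in\Z$, which proves (a).

\textbf{Step (2).} Call a component of $X\setminus\pi^{-1}(\gamma)$ \emph{split}
if its preimage in $\wh X$ is disconnected. A component containing an odd point
is not split. Relations among the $c_i$ correspond to anti-invariant $2$-chains
that are constant on the complementary components in $\wh X$. So there is one
independent relation for each split component. The $c_i$ span a line, so there
are $k-1$ split components. Each has at least two boundary curves, since
$c_i\neq0$. It follows that
\begin{equation}\label{eq:two}
\text{the nonsplit components have at most two boundary curves in total.}
\end{equation}

\textbf{Step (3).} We claim that a disk containing three odd points has
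connected preimage in $X$. Loops around the first two and the last two points
lift to classes $\alpha,\beta$ in $\wh Y$ with $\alpha\cdot\beta=1$. Suppose
that the preimage has distinct components $X_1,X_2$, of degrees $N_1,N_2$. Let
$\alpha_1$ be the part of $\wh\pi^!\alpha$ over $X_1$, and let $\beta_2$ be the
part of $\wh\pi^!\beta$ over $X_2$. These anti-invariant classes have disjoint
representatives. But \eqref{eq:transfer} gives
$\alpha_1=(N_1/N)\wh\pi^!\alpha$, and so $\alpha_1\cdot\beta_2=N_1N_2/N\neq0$.
This proves the claim.

In (b), the preimage of the given side is therefore one nonsplit component with
$k$ boundary curves. So \eqref{eq:two} proves (b), and also (c) when $r\geq2$.
Suppose that $r=1$ and $k=2$ in (c). By \eqref{eq:two}, each side has a nonsplit
component with one boundary curve. It then has a split component with one
boundary curve, which is impossible.
\end{proof}

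Write $\sigma_y\in S_N$ for the monodromy at $y\in B$, with respect to a
standard system of loops. Any subproduct of the $\sigma_y$, taken in order, is
the monodromy of a simple closed curve.

\begin{lemma}\label{lem:odd}
The degree $N$ is odd and at least three. There is at most one odd point $y$ for
which $\sigma_y$ fixes a sheet.
\end{lemma}

\begin{proof}
\textbf{Step (1).} If $N=1$, then $F=0$. If $N=2$, then $\wh X\to Y$ has deck
group $(\Z/2)^2$, and $F$ is the cohomology of the third intermediate double
cover $Y'$. Since $F\neq0$, a loop around two branch points of $Y'$ lifts to a
nonseparating curve in $Y'$. Then $F$ does not vanish on its lifts to $\wh X$, a
contradiction.

\textbf{Step (2).} Suppose that $N\geq4$ is even. Call an odd point of $Y$
\emph{plain} if no odd point of $q$ lies over it. By (iii), its monodromy is an
involution without fixed sheets. If three odd points were not plain, then by
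Lemma~\ref{lem:lifts}(c) the product of any two of their monodromies would be an
$N$-cycle. The three signs would be pairwise opposite, which is absurd. So there
are at least $2r$ plain points.

Any two plain monodromies $\sigma_1,\sigma_2$ generate a transitive group.
Indeed, $\sigma_1\sigma_2$ has two cycles in each orbit, and it has at most two
cycles by Lemma~\ref{lem:lifts}(a),(b). Call these two cycles the colors. Both
$\sigma_1$ and $\sigma_2$ exchange the colors. Any two sheets of different
colors are exchanged by one of the involutions
$\varrho=(\sigma_1\sigma_2)^j\sigma_1$. By braiding the two points, we can make
any such $\varrho$ the monodromy of one of them, without changing the monodromy
at the remaining points of $B$.

If $r\geq2$, there are two more plain monodromies $\sigma_3,\sigma_4$. Each
generates a transitive group with every $\varrho$. As $N>2$, it shares no
transposition with any $\varrho$, and so it preserves the colors. Then
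$\langle\sigma_3,\sigma_4\rangle$ is not transitive, a contradiction.

If $r=1$, let $y$ be either of the other odd points, and let $z$ be any even
point of $B$. By Lemma~\ref{lem:lifts}(a), no $\varrho\sigma_y$ or
$\varrho\sigma_y\sigma_z$ fixes a sheet. Hence $\sigma_y$ and $\sigma_z$
preserve the colors. So $\pi$ factors through the double cover branched at the
first two points. Then $\wh\pi$ factors through a connected unramified double
cover of $\wh Y$, contrary to (ii).

\textbf{Step (3).} Thus $N$ is odd, and an odd point of $q$ lies over every odd
point of $Y$. By Lemma~\ref{lem:lifts}(c),
\begin{equation}\label{eq:cycle}
\text{every curve $\gamma$ as in Lemma~\ref{lem:lifts} has an $N$-cycle as
monodromy.}
\end{equation}
Suppose that the monodromies $\sigma_2,\sigma_3$ at two odd points both fix a
sheet, and let $\sigma_1$ belong to a third odd point. Twisting about the curve
around the first two points conjugates $\sigma_2$ by any power of the $N$-cycle
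$\sigma_1\sigma_2$. We can thus arrange that $\sigma_2$ and $\sigma_3$ fix the
same sheet. This contradicts \eqref{eq:cycle}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:genus}]
\textbf{Step (1).} Let $N=3$. By \eqref{eq:cycle}, the monodromies at odd points
all have the same sign, and those at even points are even permutations. By
Lemma~\ref{lem:odd}, all of them lie in $A_3=\Z/3$. By \eqref{eq:cycle} again,
we may take the monodromy to be $1$ at every odd point, with at most one
exception where it is $0$.

The sums $1+1+1$ and $1+1+2+2$ vanish. So \eqref{eq:cycle} allows at most one
even branch point, with monodromy $2$. If there are at least six odd points, the
sum $0+1+1+1$ excludes the exceptional point. The sum of six ones then shows
that there are exactly six. Since the total monodromy vanishes, there is no even
branch point in that case. Thus $\pi$ has between three and six branch points,
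and $1\leq g\leq4$.

\textbf{Step (2).} Let $N\geq5$. Write $e_x\pi$ for the cone angle at $x$, so
that $e_x-2$ is the order. Put
\[
w(e):=e+\frac2e\quad(e\text{ odd}),\qquad
w(e):=e-\frac4e\quad(e\text{ even}).
\]
For a Teichm\"uller curve of nonsquare differentials, let $\Lambda^\pm$ be the
sum of the nonnegative exponents on $H^1_\pm$ of the double cover.
Eskin--Kontsevich--Zorich \cite[Theorem~2]{EKZ} proved that
\[
\Lambda^+=\frac1{24}\sum_x\Bigl(e_x-\frac4{e_x}\Bigr)
+\frac{\pi^2}3c_{\rm area},\qquad
\Lambda^--\Lambda^+=\frac14\sum_{x\text{ odd}}\frac1{e_x},
\]
where $c_{\rm area}>0$. Move $q_Y$ and $B$ to a point with rational period
coordinates, so that $q$ and $q_Y$ generate Teichm\"uller curves. The norm on
$F$ is parallel, so $\Lambda^-(q)=\Lambda^-(q_Y)$. Also $\Lambda^+(q_Y)=0$.
Hence
\begin{equation}\label{eq:EKZ}
\sum_{x\in X}w(e_x)<6\sum_{y\in Y\text{ odd}}\frac1{e_y}.
\end{equation}

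Let $P=4+\sum(e_y-2)$ be the number of poles of $q_Y$, where the sum runs over
its zeros. By Lemma~\ref{lem:odd}, the fibers over the poles contribute at least
$\frac{11}3(P-1)+3$ to the left side of \eqref{eq:EKZ}. The fiber over a zero of
angle $e\pi$ contributes at least $5(e-4/e)$ if $e$ is even. By (iii), it
contributes at least $5e$ if $e$ is odd. Therefore, summing over the zeros of
$q_Y$,
\[
\s_{\,}\!\!\sum_{e\text{ even}}\Bigl(5e-\frac{20}e-\frac73(e-2)\Bigr)
+\sum_{e\text{ odd}}\Bigl(5e-\frac6e-\frac73(e-2)\Bigr)<10 .
\]
Every summand exceeds $10$. So $q_Y$ has four poles and no zeros, and
\eqref{eq:EKZ} becomes
\[
4g-4+\sum_x\bigl(w(e_x)-e_x+2\bigr)=\sum_xw(e_x)<24 .
\]
The terms $w(e_x)-e_x+2$ are nonnegative, and exceed $2$ at odd points. There
are at least four odd points, so $g\leq4$.

Finally, $q$ has at least three odd zeros. If $g=0$, it has at least seven
poles, and then $\sum w(e_x)\geq11+21$. So $g\neq0$.
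\end{proof}

% ================================================================
\section{Collision of two odd singularities}
% ================================================================

We now show that $\RR$ cannot contain a whole component $\Q$ of a stratum.

\begin{definition}\label{def:collision}
A \emph{collision} in $\Q$ is a differential $q_1\in\Q$, together with a
decomposition of its surface into two unions $R,C$ of horizontal flat annuli of
rational moduli, with $\Sigma$ contained in the boundaries of the annuli. Let
$(X_\eps,q_\eps)$ be obtained by multiplying the heights in $R$ by $\eps$. We
require that, as $\eps\to0$, the surfaces $X_\eps$ converge in $\T$, two odd
points $p,p'$ have the same limit, and no other points of $\Sigma$ come
together.
\end{definition}

\begin{lemma}\label{lem:exists}
Let $g=0$ or $g\geq5$. Every component $\Q$ of a stratum with an unmarked odd
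zero contains a collision.
\end{lemma}

\begin{proof}
Let $p$ be an unmarked zero of odd order $k$, and let $p'$ be another odd point,
of order $k'\geq-1$. Regular marked points may be placed in $C$ at rational
heights, so we ignore them.

\textbf{Step (1).} Consider the stratum of nonsquare differentials in which
$p,p'$ are replaced by one point $z_0$ of order $k+k'$. It is nonempty
\cite{Lanneau}. Differentials with a single horizontal cylinder are dense in
every component of a stratum \cite{Lanneau,DGZZ}. Choose one, $(X_0,q_0)$, with
cylinder $C$ and rational lengths. If $k+k'=0$, take $z_0$ on the boundary of
$C$.

We thicken the horizontal critical graph. Replace each vertex of valence $m$,
other than $z_0$, by a vertical star with $m$ legs. Replace $z_0$ by a planar
vertical tree consisting of an edge $pp'$ of length one, with $k+1$ legs at $p$
and $k'+1$ legs at $p'$. Replace each horizontal edge by a rectangle of the same
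width, and glue its vertical sides along the trees between the tips of
consecutive legs. Equality of the two vertical sides gives one linear equation
per edge for the lengths of the legs.

This system can be solved. Otherwise there would be a nontrivial linear relation
among its homogeneous parts. Such a relation assigns opposite numbers to the two
ends of each edge, and to consecutive half-edges at each vertex. It orients a
component of the graph alternately inward and outward at every vertex. The two
sides of an edge then belong to different boundary circles of $C$, and the
orientation extends over $C$. This would make $q_0$ a square.

Adding a large constant to all legs gives a positive rational solution. Let $R$
be the union of the rectangles, and glue $C$ back in. The resulting differential
$q_1$ has orders $k,k'$ at $p,p'$, and all its horizontal leaves are compact.

Outside disks of radius $\sqrt\eps$ about the vertices, stretching $C$ over the
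thin rectangles gives a $(1+o(1))$-quasiconformal map from $X_0$ to $X_\eps$.
Each omitted piece is a disk with at most one marked point, because $p$ is
unmarked. Hence $X_\eps\to X_0$ in $\T$, and we have a collision.

\textbf{Step (2).} It remains to place the collision in $\Q$. Label all zeros and
poles. In genus zero the labeled stratum is a $\C^*$-bundle over a configuration
space. It is connected, and we are done.

For $g\geq5$, Lanneau \cite{Lanneau} proved that an unlabeled stratum has exactly
one nonhyperelliptic component. Any other component is hyperelliptic, that is,
it consists of the double covers of a genus zero stratum with prescribed
branching. In the hyperelliptic case, $p$ lies over an unbranched odd zero.
Collide this zero with a branched pole on the sphere. Upstairs, $p$ collides
with its conjugate, and the branch points stay distinct. This is a collision in
$\Q$.

In the nonhyperelliptic case, choose $q_0$ not invariant under a hyperelliptic
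involution. Then $q_\eps$ lies in the nonhyperelliptic component. We check that
the labeled version of that component is connected. Let $k_1,\dots,k_j$ be the
orders. Consider the space $\mathcal Z$ of tuples $(X,z_1,\dots,z_j)$, with
coincidences allowed, cut out by
\[
\mathcal O_X\Bigl(\sum k_iz_i\Bigr)\cong K_X^2 .
\]
Choose a point with $z_1=\dots=z_j$ whose differential is neither a square nor
invariant under a hyperelliptic involution. At a nonsquare differential, this
equation is transverse even after restriction to the locus $z_1=\dots=z_j$
\cite{Schmitt}. So $\mathcal Z$ is smooth there, and the differences $z_i-z_1$
are part of a coordinate system. The nearby tuples of distinct points therefore
form a connected set, invariant under permutations of labels of equal order.
This proves connectedness.
\end{proof}

\begin{proposition}\label{prop:collision}
If $q_1$ is a collision, then $q_1\notin\RR$.
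\end{proposition}

\begin{proof}
\textbf{Step (1).} Define a holomorphic map $E:\HH^2\to\T$ by using the
coordinates $x+t_1y$ on $R$ and $x+t_2y$ on $C$. Then $E(t,t)=\tau_{q_1}(t)$. For
some integer $m>0$, translation by $(m,m)$ is induced by a multitwist $D$.

Suppose that $\Phi_0$ is a retraction. The averages of the retractions
$\Phi_0\circ D^j-jm$, for $0\leq j<J$, subconverge to a retraction $\Phi$ with
$\Phi\circ D=\Phi+m$. Following \cite{Markovic,GM}, we show that $\Phi\circ E$ is
linear.

The function $h(s,t):=\Phi(E(t+s,t))-t$ is $m$-periodic on the half-plane
$\Im t>\max(0,-\Im s)$. Apply the Schwarz lemma to $e^{2\pi i(h+t)/m}$, as a
function of $e^{2\pi it/m}$. It gives
\[
\Im h\geq-\max(0,-\Im s).
\]
The mean of $h$ over a period is an entire function of $s$ that satisfies the
same bound and vanishes at $0$. So it equals $\alpha s$ with $\alpha$ real. For
real $s$, the function $\Im h$ is nonnegative with mean zero, and hence
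$h=\alpha s$. Therefore
\[
\Phi\bigl(E(t_1,t_2)\bigr)=\alpha t_1+(1-\alpha)t_2 .
\]

In particular, $\Phi(\tau_{q_\eps}(t))=(\alpha\eps+1-\alpha)t$. By
\eqref{eq:support}, $d\Phi_{X_\eps}$ is a multiple of $q_\eps$. Evaluating it on
$\partial_{t_1}E$ at $\eps=1$ gives $\alpha=\Area(R)/\Area(q_1)$. Evaluating it
along $\tau_{q_\eps}$ then shows that the multiple does not depend on $\eps$.
Thus a constant multiple $Q$ of $d\Phi$ is a holomorphic family of quadratic
differentials on all of $\T$, with
\[
Q(X_\eps)=q_\eps .
\]
At $X_0:=\lim X_\eps$ we have $Q(X_0)\neq0$, since its area is $\Area(C)$.

\textbf{Step (2).} Let $Z$ be the smallest germ of a complex analytic set at
$X_0$ that contains $X_\eps$ for all small $\eps>0$. The path is real analytic
for $\eps>0$, so $Z$ is irreducible. Prescribing the multiplicities of the zeros
of $Q$, and their positions at marked points, is a closed analytic condition
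near $X_0$ if $p=p'$ is allowed. It holds on the path, and hence on $Z$.

Let $Z^\circ$ be the set of smooth points of $Z$ at which $p\neq p'$. It is
connected in a suitable neighborhood of $X_0$, and it contains $X_\eps$ for small
$\eps$ outside a discrete set. The family $Q$ maps it into the stratum of $q_1$.

Let $\delta\in H_1(\wh X)$ be the preimage of a short arc from $p$ to $p'$. Its
period on the path is a nonzero multiple of $\eps$. Indeed, the shortest such arc
is a saddle connection whose length tends to zero, and its period has constant
real part and affine imaginary part. Over $Z^\circ$, monodromy only braids
$p,p'$ inside a disk. A half twist lifts to the Dehn twist about $\delta$.

The anti-invariant cycles with zero intersection with $\delta$ are spanned by
$\delta$ and by cycles avoiding the preimage of that disk. Their periods are
bounded, single-valued holomorphic functions on $Z^\circ$, and are thus
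meromorphic on $Z$. By minimality of $Z$, every affine relation between them that
holds on the path holds on $Z^\circ$.

Use the period of $\delta$ to extend $\eps$ to $Z^\circ$. On the path, the
absolute class of $\omega=\sqrt Q$ has the form $v_0+\eps v_1$, with
$v_1(\delta)\neq0$. Near a point of the path in $Z^\circ$ we therefore have
\[
[\omega]=v_0+\eps v_1+u\,\delta^* .
\]
Here $\delta^*$ is Poincar\'e dual to $\delta$, and $u$ is a holomorphic function
that vanishes on the path.

\textbf{Step (3).} A variation of $\omega$ by a closed form $\eta$ changes the
complex structure by the Beltrami differential $\eta^{0,1}/\omega$. Its pairing
with $Q=\omega^2$ is a constant multiple of $\int_{\wh X}\omega\wedge\eta$. So on
$Z^\circ$, the form $\langle[\omega],d[\omega]\rangle$ is a constant multiple of
$d\Phi$, where the bracket is the intersection form. It is therefore closed,
which means that
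\[
v_1(\delta)\,d\eps\wedge du=0 .
\]
Thus $u$ is locally a function of $\eps$. It vanishes for real $\eps$, so
$u\equiv0$. By analytic continuation, every absolute period is single-valued on
$Z^\circ$.

Choose a holomorphic disk in $Z$, centered at $X_0$ and otherwise contained in
$Z^\circ$. The function $(p-p')^2$ vanishes at its center. So the monodromy
around the center is a positive power of the twist about $\delta$. Take an
anti-invariant cycle $\gamma$ with $\gamma\cdot\delta\neq0$. By the
Picard--Lefschetz formula, its period changes by a nonzero multiple of $\eps$.
This is a contradiction.
\end{proof}

% ================================================================
\section{The classification and the exceptional torus}
% ================================================================

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency is Kra's theorem \cite{Kra,McMullen,GM}. Conversely, suppose that a
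differential in $\RR$ has an unmarked odd zero. Choose $\M$ in its stratum as in
Section~\ref{sec:linear}. Proposition~\ref{prop:genus} gives $F=0$, and
Theorem~\ref{thm:tangent} gives $\ker\pr\subset V$. So $\M$ is open and closed in
the stratum, and is a component of it. By Lemma~\ref{lem:exists}, it contains a
collision. This contradicts Proposition~\ref{prop:collision}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:distance}]
The two points lie on the disk $\tau_q$ of their Teichm\"uller map. By Montel's
theorem, their Carath\'eodory distance is realized by some $\Phi:\T\to\HH$. By
the Schwarz lemma, it equals their Teichm\"uller distance exactly when
$\Phi\circ\tau_q$ is an automorphism. Apply Theorem~\ref{thm:main}.
\end{proof}

For the counterexample we use the following facts from Allcock--Carlson--Toledo
\cite[\S2]{ACT}. Let $G$ be a cubic form defining a smooth surface in
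$\mathbb P^3$, and put $P:=v^3+G$. Write $\Omega$ for the standard homogeneous
volume form on a projective space. The class
\[
\eta:=\Res\frac{v\,\Omega}{P^2}\in H^3(\{P=0\};\C)
\]
lies in a five-dimensional eigenspace of the symmetry $v\mapsto e^{2\pi i/3}v$.
The intersection form gives this eigenspace a Hermitian form of signature
$(4,1)$, and $\eta$ spans a negative line. For a family of smooth cubic surfaces
over a simply connected base, $[\eta]$ is thus a holomorphic map to the ball
$\mathbb B^4\subset\mathbb P^4$.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Extra regular marked points can be removed by a forgetful map, so we take $n=3$.

\textbf{Step (1).} Embed a torus with marked points $x_1,x_2,x_3$ in
$\mathbb P^2$ by the divisor $x_1+x_2+x_3$. We get a smooth cubic $\{f=0\}$ and a
transverse line $\{l=0\}$. The cubic surface
\[
f(x,y,z)+w^2\,l(x,y,z)=0
\]
is smooth, since a singular point would give a singular point of the curve or a
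tangency with the line. Its period point defines a holomorphic map
\[
\Pi:\T_{1,3}\longrightarrow\mathbb B^4 .
\]

\textbf{Step (2).} For $\lambda\in\C\setminus\{0,1\}$, take
\[
f=y^3+xz(x-z),\qquad l=x-\lambda z .
\]
The function $x/z$ is a triple cover of the sphere, totally ramified over
$0,1,\infty$. The marked points form its fiber over $\lambda$. Let $q$ be the
pullback of
\[
\frac{dx^2}{x(x-1)(x-\lambda)} .
\]
It has simple poles at the marked points, and simple zeros at the three unmarked
ramification points. The disk $\tau_q$ parametrizes this family by the period
$t\in\HH$ of the double cover of the sphere branched at $0,1,\infty,\lambda$.
That elliptic curve is the plane cubic
\[
K_\lambda(x,z,w):=xz(x-z)+w^2(x-\lambda z)=0 .
\]
Along the disk we therefore have $P=v^3+y^3+K_\lambda$.

\textbf{Step (3).} For $j\geq2$ and a form $A(x,z,w)$ of degree $3j-6$, compare
the classes
\[
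(j-2)!\,\Res\frac{A\,\Omega}{K_\lambda^{\,j-1}}
\qquad\text{and}\qquad
(j-1)!\,\Res\frac{vA\,\Omega}{P^{\,j}} .
\]
Denote either of them by $[A]_j$. For $A$ independent of $\lambda$, and for a
form $B(x,z,w)$ of degree $3j-5$, both satisfy
\[
\partial_\lambda[A]_j=-[A\,\partial_\lambda K_\lambda]_{j+1},\qquad
[B\,\partial_\xi K_\lambda]_{j+1}=[\partial_\xi B]_j\quad(\xi=x,z,w).
\]
The second identity is Griffiths' reduction of the pole order \cite{Griffiths}.
These rules compute the second-order Picard--Fuchs equation of the holomorphic
form on $\{K_\lambda=0\}$. Hence $\eta=[1]_2$ satisfies the same equation, and
\[
\Pi(\tau_q(t))=[\eta_0+t\eta_1]
\]
for constant vectors $\eta_0,\eta_1$.

The elliptic curves vary, so for general $\lambda$ the cubic
$\partial_\lambda K_\lambda$ is nonzero in the Jacobian ring of $K_\lambda$. Then
$v\,\partial_\lambda K_\lambda$ is nonzero in the Jacobian ring of $P$. By
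\cite{Griffiths}, $\partial_\lambda\eta$ is not proportional to $\eta$. Thus
$\eta_0$ and $\eta_1$ are independent.

\textbf{Step (4).} The projective line spanned by $\eta_0,\eta_1$ meets
$\mathbb B^4$ in a round disk. In the coordinate $t$, this disk contains $\HH$.
It is invariant under the monodromy of the family, which acts on $t$ as the
modular group of level two. The disk is therefore $\HH$ itself.

Orthogonal projection onto $\C\eta_0+\C\eta_1$ retracts $\mathbb B^4$
holomorphically onto this disk. Its composition with $\Pi$ is a holomorphic map
$\Phi:\T_{1,3}\to\HH$ with $\Phi\circ\tau_q=\mathrm{id}$.
\end{proof}

\begin{remark}[The role of the genus]\label{rem:low}
Theorem~\ref{thm:tangent} and Proposition~\ref{prop:collision} hold in every
genus. The hypothesis on $g$ enters only through Proposition~\ref{prop:genus} and
Lemma~\ref{lem:exists}. The double cover of the differential in
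Theorem~\ref{thm:example} is the Ornithorynque of Forni--Matheus. All its
nontautological exponents vanish \cite{FMZ}, in agreement with
Theorem~\ref{thm:tangent}. We leave open whether there are further exceptions
with $1\leq g\leq4$.
\end{remark}

\end{document}
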